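\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{fact}{Fact}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{Wild attractors exist in degree four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a real quartic polynomial can have a wild Cantor attractor. In every degree $d\ge4$ we find a polynomial with only real, simple critical points which is topologically mixing on an interval, although almost every orbit in that interval converges to a Cantor set. This follows from a description of the typical orbits of Fibonacci polynomials: the postcritical set is a wild attractor exactly when the critical order is at least six. In order four, which occurs in the cubic family, typical orbits are dense but equidistribute on the Cantor set. The proof is not computer-assisted.
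\end{abstract}

\maketitle

\section{Introduction}

Milnor \cite{Mi} asked whether the topologically generic orbits of an interval map and its Lebesgue typical orbits must have the same attractor. For real quadratic polynomials the answer is yes, by a theorem of Lyubich \cite{L}. The reason is decay of geometry, and the result extends to smooth unimodal maps of critical order at most two \cite{GSS,Sh}.

For larger critical order the geometry of Fibonacci maps is bounded \cite{KN}. Bruin, Keller, Nowicki and van Strien \cite{BKNS} proved that these maps have a wild attractor when the order is sufficiently large, without giving a value for it. To our knowledge, no polynomial of specified degree has been shown to have a wild attractor since then. The closest result is due to Dudko and Gaidashev \cite{DG}. By rigorous computer estimates they showed that Fibonacci maps have no wild attractor at the order $3.8$ and have one at the order $5.1$. They conjectured that the latter holds for all larger orders. That order six should suffice was, as far as we know, first suggested by experiments of Lyubich and Sutherland.

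With several critical points, decay of geometry can fail even when all of them are quadratic. \'Swi\c atek and Vargas \cite{SV} found a non-renormalizable cubic polynomial with bounded geometry. In the other direction, Ji and Ma \cite{JM} proved decay of geometry and absence of Cantor attractors for a class of Fibonacci-like cubic polynomials. Ji \cite{J} constructed bimodal wild attractors with critical points of large order, and raised the question for cubic polynomials. It was remarked in \cite{BKNS} that sufficiently many quadratic critical points, placed on one orbit, should also produce a wild attractor.

We show that three are enough. Thus the least degree of a real polynomial with real critical points and a wild attractor is three or four. The main step is to find the sign of the drift of the Fibonacci random walk for every even order. We encode the walk by a map with two full branches. The renormalization equation gives exact relations between the values of its invariant density at three points, and a convexity property of the density controls it in between. What remains are a few elementary inequalities in one variable, and those for order six cover all higher orders at once.

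\subsection{Preliminaries}
Lebesgue measure is denoted by $|\cdot|$. A continuous map $f$ of a compact interval $I$ is (topologically) \emph{mixing} if, for every interval $U\subset I$ and every compact set $Z\subset\operatorname{int}I$, we have $f^n(U)\supset Z$ for all large $n$. In that case $\omega(x)=I$ for a residual set of $x$. An invariant Cantor set $\Omega$ of a mixing map is a \emph{wild attractor} if $\{x:\omega(x)=\Omega\}$ has positive measure.

We use the standard properties of the Schwarzian derivative $Sh=h'''/h'-\frac32(h''/h')^2$; see \cite[Chapter IV]{MS}. If $Sh\ge0$, then $|h'|^{-1/2}$ is concave and $h$ does not expand the hyperbolic metric of an interval. If $f$ is a real polynomial with only real critical points, then $Sf<0$. The inverse branches of its iterates then obey the \emph{Koebe principle}: those defined on an interval $U'$ have distortion on $U\Subset U'$ bounded in terms of the space around $U$ in $U'$. An open interval is \emph{nice} if the orbits of its endpoints never enter it.

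\subsection{Box mappings}

\begin{definition}
A \emph{box mapping} is a continuous map $g:I^1\cup J^1\to I^0$ such that
\begin{itemize}
\item $I^0,I^1,J^1$ are open intervals, and $I^1,J^1$ have disjoint closures contained in $I^0$;
\item $g:J^1\to I^0$ is a homeomorphism;
\item $g:I^1\to I^0$ is proper, with two monotone laps meeting at a turning point $c$.
\end{itemize}
It has \emph{order} $\ell$ if it is real analytic and its only critical point is $c$, of local degree $\ell$. It is \emph{renormalizable} if $g(c)\in J^1$ and $g^2(c),g^3(c)\in I^1$. In that case let $I^2$ be the component of $g^{-2}(I^1)$ containing $c$, and $J^2$ the component of $g^{-1}(I^1)$ containing $g^2(c)$. The \emph{renormalization} of $g$ is the box mapping $I^2\cup J^2\to I^1$ equal to $g^2$ on $I^2$ and to $g$ on $J^2$. We call $g$ a \emph{Fibonacci} box mapping if this step can be repeated indefinitely, and we write
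\[
g_1=g,\qquad g_n:I^n\cup J^n\to I^{n-1}
\]
for the resulting sequence.
\end{definition}

\begin{definition}
For even $\ell$, let $\mathscr F_\ell$ be the class of real polynomials $f$ with the following properties.
\begin{itemize}
\item[(1)] There is a real recurrent critical point $c$ with bounded orbit, and this orbit contains every critical point of $f$ in $\mathbb C$.
\item[(2)] $f$ is mixing on the convex hull $I$ of $\Omega=\omega(c)$.
\item[(3)] Two branches of the first return map to some interval $I^0\subset I$ form a Fibonacci box mapping of order $\ell$ with turning point $c$.
\end{itemize}
\end{definition}

The classical Fibonacci polynomial $x^\ell+b_\ell$ belongs to $\mathscr F_\ell$; one takes for $I^0$ an interval of its principal nest \cite{LM,BKNS}. In Section 2 we show that $\mathscr F_{2^{d-1}}$ contains a polynomial of degree $d$ with simple critical points.

\subsection{Statement of results}

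\begin{thm}\label{thm:1}
For every $d\ge4$ there are a real polynomial $f$ of degree $d$, an invariant interval $I$ and a minimal Cantor set $\Omega\subset I$ such that
\begin{itemize}
\item all critical points of $f$ are real and simple, and they belong to $\Omega$;
\item $f$ is mixing on $I$, so $\omega(x)=I$ for a residual set of $x\in I$;
\item $\omega(x)=\Omega$ for Lebesgue almost every $x\in I$.
\end{itemize}
\end{thm}

For $f\in\mathscr F_\ell$ the set $\Omega$ is a minimal Cantor set with a unique invariant probability measure $\mu_\Omega$; see Lemma \ref{lem:top}.

\begin{thm}\label{thm:2}
Let $f\in\mathscr F_\ell$.
\begin{itemize}
\item[(1)] If $\ell\ge6$, then $\omega(x)=\Omega$ for almost every $x\in I$.
\item[(2)] If $\ell=4$, then for almost every $x\in I$
\[
\omega(x)=I\qquad\text{and}\qquad \frac1n\sum_{j<n}\delta_{f^j(x)}\longrightarrow\mu_\Omega\quad\text{weakly}.
\]
In particular $f|I$ has neither a wild attractor nor an absolutely continuous invariant probability measure.
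\end{itemize}
\end{thm}

The quadratic Fibonacci polynomial has such a measure, and has no wild attractor \cite{LM}. So the three regimes found by Bruin and Todd \cite{BT} in a piecewise linear model all occur for polynomials.

\begin{cor}
The Fibonacci polynomial $x^\ell+b_\ell$ has a wild attractor if and only if $\ell\ge6$.
\end{cor}

\begin{cor}\label{cor:cubic}
There is a bimodal cubic polynomial in $\mathscr F_4$. Almost every orbit in $I$ is dense, but equidistributes on the Cantor set which contains the two critical points.
\end{cor}

We do not decide whether some other cubic polynomial has a wild attractor. Corollary \ref{cor:cubic} only shows that the present construction stops at degree four. Nor do we treat non-integer orders, since we use a convergence theorem for renormalization which is stated for even orders. On the complex side, Zhang \cite{Z} has recently proved that quartic Fibonacci Julia sets have zero area; that result is not used here.

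The random walk method comes from \cite{BKNS}, and its reduction to a drift at the fixed point of renormalization appears in \cite{MoS,LS}. The study of such fixed points through their inverse branches follows Epstein \cite{E}, and the cone of densities is that of Misiurewicz \cite{Mis}. The new part is the determination of the sign of the drift.

Section 2 constructs the polynomials and the walk. Section 3 gives explicit bounds for the limit of renormalization. The drift is estimated in Section 4, and the theorems are proved in Section 5.

\section{Combinatorics}

\subsection{The postcritical set}
Let $f\in\mathscr F_\ell$ and let $g$ be its box mapping. Write $g_n|I^n=f^{s_n}$. For $n\ge2$ we have $g_n|J^n=f^{s_{n-1}}$ and $s_{n+1}=s_n+s_{n-1}$. The intervals $f^j(I^n)$, $0\le j\le s_n$, and $f^j(J^n)$, $0\le j\le s_{n-1}$, are the \emph{floors} of level $n$. Each of them meets $\Omega$.

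\begin{lem}\label{lem:top}
\begin{itemize}
\item[(1)] The maximal length of a floor of level $n$ tends to zero.
\item[(2)] $\Omega$ is a minimal, uniquely ergodic Cantor set.
\item[(3)] $\Omega\cap\overline{I^{n-1}}\subset I^n\cup J^n$ for $n\ge2$.
\item[(4)] If $n\ge 2$ and $j\ge0$ is minimal with $g^j(x)\in I^n$, then $g^j$ maps an interval around $x$ diffeomorphically onto $I^{n-1}$. For $f=x^\ell+b_\ell$ the same holds with $f$ in place of $g$.
\end{itemize}
\end{lem}

\begin{proof}
These facts are standard \cite{LM,Ma}, and we recall the reasons.

(1) Since $f^{s_n}(I^n)\subset I^{n-1}$ and $s_n\to\infty$, mixing gives $|I^n|\to0$. Mixing also shows that the images of intervals of length at least $\epsilon$ have length bounded below in terms of $\epsilon$. Every floor of level $n$ has an image in $I^{n-1}$.

(2) The $g_n$-itinerary of $c$ is the fixed word of the substitution $I\mapsto IJ$, $J\mapsto I$. Its letters recur with bounded gaps and have uniform frequencies. By (1), $c$ is uniformly recurrent and non-periodic, and Birkhoff averages of continuous functions converge uniformly along its orbit. So $\Omega$ is infinite, minimal and uniquely ergodic. It contains no interval, because periodic points are dense in $I$.

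(3) The orbit of $c$ meets $I^{n-1}$ only in $I^{n+1}\cup J^{n+1}\cup g_n(I^{n+1})$, whose closure lies in $I^n\cup J^n$. Apply this at the levels $n-1$ and $n$.

(4) The interval $I^{n-1}$ is nice. Hence a component of $g^{-i}(I^{n-1})$, $i\ge1$, which contains $c$ lies in $I^n$. By minimality of $j$, no such component occurs along the orbit of $x$ before time $j$.
\end{proof}

\subsection{Polynomials with simple critical points}

\begin{prop}\label{prop:real}
For every $d\ge3$, the class $\mathscr F_{2^{d-1}}$ contains a polynomial of degree $d$ with simple critical points.
\end{prop}

\begin{proof}
We first build a piecewise linear model. Let $T:[0,1]\to[0,1]$ be the continuous map with $d$ full laps of slope $\pm d$ and $T(0)=0$. Put
\[
c_i=i/d,\qquad V_i=(c_i-d^{-3},c_i+d^{-3}),\qquad 1\le i\le d-1,
\]
and set $V_d=V_1$. The iterate $T^n$ maps the points within $d^{-n}$ of $T(c_i)\in\{0,1\}$ affinely onto $[0,1]$. Let $W_i^n(V_j)$ be the preimage of $V_j$ under this branch. This interval and its first $n-1$ images lie within
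\[
(1-d^{-1}+d^{-3})/d<d^{-1}-d^{-3}
\]
of $\{0,1\}$, so they avoid all the $V_i$.

For $t\in V_1$, let $F_t=T$ outside $\bigcup V_i$. On $V_i$ let $F_t$ be a symmetric tent with the same boundary values as $T$. Its extreme value is chosen in $W_i^4(V_{i+1})$ so that
\[
F_t^5(c_i)=c_{i+1}\quad(i<d-1),\qquad F_t^5(c_{d-1})=t.
\]
All slopes of $F_t$ are at least $d-d^{-1}\ge 8/3$ in absolute value.

Put $I^0=V_1$ and $c=c_1$. The first return map to $I^0$ has a central branch $F_t^{5(d-1)}:I^1\to I^0$. This is a proper symmetric tent with extreme value $t$, and the image of $\partial I^1$ does not depend on $t$. The closure of $W_1^2(V_1)$ consists of points at distance strictly between $d^{-4}$ and $d^{-2}$ from $T(c_1)$. So this interval has two preimages in $V_1$, one on each side of $I^1$, and $F_t^3$ returns each of them homeomorphically onto $I^0$. Let $J^1$ be the one on the side opposite to the image of $\partial I^1$.

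We have obtained a continuous family of box mappings $g$ with the following property.
\begin{itemize}
\item[($*$)] $J^1$ and $g(\partial I^1)$ lie on opposite sides of $I^1$. As $t$ crosses some compact interval, $g(c)$ moves through $J^1$ from one endpoint to the other.
\end{itemize}
For these parameters $g(I^1)\supset\overline{I^1}$, and $g^2(c)$ crosses $I^0$. Restrict to parameters for which $g^2(c)$ crosses $I^1$. The set $I^1\cap g^{-1}(I^1)$ has a component on each side of $I^2$. Let $J^2$ be the one opposite to $g^2(\partial I^2)$, and restrict further so that $g^2(c)$ crosses $J^2$. Then the renormalized family satisfies ($*$) on a compact interval interior to the previous one. By induction there is a parameter for which $g$ is a Fibonacci box mapping. Call the corresponding map $F$.

An interval containing at most one turning point of $F$ is expanded by a factor at least $4/3$. So every interval has an image containing two consecutive turning points, and all later images contain $[d^{-4},1-d^{-4}]$. These images contain longer and longer initial pieces of the orbit of $c$. Thus $F$ is mixing on the convex hull of $\omega(c)$. Also $F$ has no homtervals, that is, no intervals on which all iterates are monotone. As the orbit of $c$ is infinite, no turning point has an eventually periodic itinerary.

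Real polynomials of degree $d$ with $d-1$ turning points form a full family \cite[Section II.4]{MS}. So one of them, $f$, has the same kneading invariants as $F$. An attracting or parabolic cycle of $f$ would attract a critical point, which the itineraries forbid. Moreover $f$ has no wandering intervals \cite[Chapter IV]{MS}. Hence $f$ has no homtervals and is topologically conjugate to $F$. Its central branch passes through $d-1$ simple critical points, all of them along the orbit of $c$, so it has order $2^{d-1}$.
\end{proof}

\subsection{Inducing}\label{sec:ind}
Let $f\in\mathscr F_\ell$. Near $c$ we can write $g=g(c)\pm\chi^\ell$, where $\chi$ is a real analytic coordinate. We replace $g$ by a deep renormalization and work in this coordinate. Then $c=0$, all the $I^n$ are symmetric, all central branches are even, and Lemma \ref{lem:top}(3) holds for $n=1$ as well. For $x^\ell+b_\ell$ we keep the original coordinate.

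Let $A_n=\pm g_n|I^n$, with the sign chosen so that $v_n:=A_n(0)>0$. On the positive half of $I^n$ the map $A_n$ is decreasing. Let $\sigma_n$ be its inverse there, and put $z_n=\sigma_n(0)$. The definition of renormalization and evenness give
\begin{equation}\label{eq:rec}
A_{n+1}=-A_{n-1}\circ A_n,\qquad \sigma_{n+1}(x)=\sigma_n(\sigma_{n-1}(-x)).
\end{equation}
In particular $\sigma_n(z_{n-1})=z_{n+1}$ and $A_n(v_{n+1})=-v_{n+2}$, so $v_{n+1}>z_n$. The intervals $\Delta_n=(-v_{n+3},v_{n+1})$ therefore satisfy
\begin{equation}\label{eq:delta}
[0,z_n]\subset\Delta_n,\qquad \sigma_{n+1}(\Delta_n)=(0,v_{n+2})\subset\Delta_{n+1}\subset\Delta_n .
\end{equation}
Put
\[
\lambda_n=z_{n+1}/z_n,\qquad \phi_n(x)=\sigma_n(z_{n-1}x)/z_n .
\]
Then $\phi_n$ is a decreasing diffeomorphism from $[0,1]$ onto $[\lambda_n,1]$. The \emph{walk} is the map
\[
(n,x)\longmapsto
\begin{cases}
(n+1,\;x/\lambda_n)&\text{if }0\le x\le\lambda_n,\\
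(n-1,\;\phi_n^{-1}(x))&\text{if }\lambda_n<x\le1 .
\end{cases}
\]
The state $(n,x)$ has \emph{level} $n$ and stands for the points $\pm z_nx$. A step up does not move the point. A step down from level $n$ applies $g_n|I^n=f^{s_n}$ to it.

\section{The limit of renormalization}

\subsection{The functional equation}
From now on $\ell\ge4$. The following is part of Smania's hyperbolicity theorem \cite[Theorem 2]{Sm}, which builds on work of van Strien and Nowicki. The relation between the two maps of the cycle is due to Buff \cite{Bu}.

\begin{fact}\label{fact}
For each even $\ell\ge4$, renormalization followed by linear rescaling has a cycle of period two, consisting of Fibonacci box mappings of order $\ell$. They have the same central branch, and their monotone branches differ by a sign. If $g$ is any Fibonacci box mapping of order $\ell$ with even central branch, then the rescaled maps $g_n$ converge to this cycle, uniformly on a complex neighborhood of its domain.
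\end{fact}

The points $z_{n-1},z_n,z_{n+1},v_n$ are determined by $|g_n|$. Hence $\lambda_n\to\lambda\in(0,1)$ and $v_{n+1}/z_n\to v>1$. Also $z_n/|I^n|$ has a positive limit, so $|I^{n+1}|/|I^n|\to\lambda$. The maps $\phi_n$ converge with all derivatives, locally uniformly on
\[
\Delta=(-\lambda^2v,\,v)\supset[0,1],
\]
to a decreasing diffeomorphism $\phi:\Delta\to(0,v)$. These limits depend only on $\ell$. We write
\[
a=|\phi'(0)|,\qquad N=\frac{\phi''(0)}{\phi'(0)},\qquad N_1=\frac{\phi''(1)}{\phi'(1)},\qquad y=\phi(\lambda).
\]
Below, $\phi^k$ denotes a power, not an iterate.

\begin{lem}\label{lem:fe}
We have $S(\phi^k)\ge0$ on $\Delta$ for $1\le k\le\ell$, and
\begin{equation}\label{eq:id}
\phi(0)=1,\qquad\phi(1)=\lambda,\qquad\phi'(1)=-1/\lambda,\qquad(1+\lambda^2)N=\lambda^2aN_1 .
\end{equation}
\end{lem}

\begin{proof}
We may compute $\phi$ from $f=x^\ell+b_\ell$. Then $\sigma_n^\ell+b_\ell$ is an inverse branch of $\pm f^{s_n-1}$, so $S(\phi^\ell)\ge0$. Since $x\mapsto x^{k/\ell}$ has non-negative Schwarzian derivative, $S(\phi^k)\ge0$. In the limit, \eqref{eq:rec} becomes
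\[
\lambda\phi(x)=\phi\bigl(\phi(-\lambda^2x)\bigr).
\]
Differentiating this once and twice at $0$ gives the last two identities.
\end{proof}

\subsection{Real bounds}
Put $k=4$ if $\ell=4$, and $k=6$ for \emph{every} $\ell\ge6$. Let $\tau=\lambda^k$.

\begin{lem}\label{lem:cr}
We have
\begin{gather}
a\ge\frac{(1-\tau)^2}{k^2\lambda^{k-2}},\label{eq:a}\\
0<\frac{k-1-2\lambda^2+2k\tau}{1+\lambda^2}\,a\ \le\ N\ \le\ 2-\Bigl(\frac{2k}{1-\tau}-k+1\Bigr)a,\label{eq:N}\\
\frac1{1-\tau}+\frac{1-\lambda}{k\lambda a}\ \le\ \frac1{1-y^k}\ \le\ \frac1{1-\tau}+\frac{k\lambda^{k-3}(1-\lambda)}{(1-\tau)^2}.\label{eq:y}
\end{gather}
\end{lem}

\begin{proof}
The map $H=(1-\phi^k)/(1-\tau)$ is an increasing diffeomorphism of $[0,1]$ with $SH\ge0$. By \eqref{eq:id},
\begin{gather*}
H'(0)=\frac{ka}{1-\tau},\qquad H'(1)=\frac{k\lambda^{k-2}}{1-\tau},\\
\frac{H''(0)}{H'(0)}=N-(k-1)a,\qquad \frac{H''(1)}{H'(1)}=N_1-\frac{k-1}{\lambda^2}.
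\end{gather*}
Since $H$ does not expand the hyperbolic metric of $(0,1)$, the function
\[
Q(x)=\frac{H(x)}{1-H(x)}\cdot\frac{1-x}{x}
\]
is non-increasing. Its boundary values are $Q(0)=H'(0)$ and $Q(1)=1/H'(1)$. The inequalities $Q(1)\le Q(\lambda)\le Q(0)$ give \eqref{eq:a} and \eqref{eq:y}. The inequalities $Q'(0)\le0$ and $Q'(1)\le0$ read
\[
\frac{H''(0)}{H'(0)}\le2-2H'(0),\qquad \frac{H''(1)}{H'(1)}\ge2H'(1)-2 .
\]
The first is the upper bound in \eqref{eq:N}. The second gives the lower bound, by the last identity in \eqref{eq:id} and $\lambda^2H'(1)\ge k\tau$.
\end{proof}

\begin{lem}\label{lem:six}
If $\ell\ge6$, then
\[
\lambda>0.6,\qquad (1-\lambda)N/2<0.19,\qquad y\le0.65+0.35\lambda .
\]
\end{lem}

\begin{proof}
By \eqref{eq:a} and \eqref{eq:N}, $N/2\le1-G(\lambda)$, where
\[
G(\lambda)=\frac{(1-\tau)(7+5\tau)}{72\lambda^4}=\frac{7\lambda^{-4}-2\lambda^2-5\lambda^8}{72}
\]
is positive and decreasing on $(0,1)$.

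Suppose $\lambda\le0.6$. Then $G(\lambda)\ge G(0.6)>0.73$, so $N<0.54$. But \eqref{eq:a} gives $a>0.19$, and the lower bound in \eqref{eq:N} gives $N\ge3a>0.57$. This proves the first inequality.

The second is clear for $\lambda\ge0.81$, since $N<2$. On $[0.6,0.81]$ the function $G$ is convex, because $72G''=140\lambda^{-6}-4-280\lambda^6>0$. We have $G(0.7)=0.3873\ldots$ and $G'(0.7)=-2.3984\ldots$. The tangent line at $0.7$ gives $1-G(\lambda)\le2.4(\lambda-0.44)$. Hence
\[
(1-\lambda)N/2\le2.4(1-\lambda)(\lambda-0.44)\le2.4\cdot0.28^2<0.19 .
\]

For the third, let $P(x)=1+x+\dots+x^5$ and $y_0=0.65+0.35\lambda$. By \eqref{eq:y},
\[
\frac{1-y^6}{1-\lambda}\ge\frac{P(\lambda)^2}{P(\lambda)+6\lambda^3},\qquad\text{while}\qquad\frac{1-y_0^6}{1-\lambda}=0.35P(y_0).
\]
The last expression is convex in $\lambda$. It equals $1.488\ldots$ at $0.6$ and $2.1$ at $1$, so it is at most $1.5\lambda+0.6$. It therefore suffices to show that
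\begin{align*}
E(\lambda)&=\lambda^{-3}\bigl[10P(\lambda)^2-(15\lambda+6)(P(\lambda)+6\lambda^3)\bigr]\\
&=4\lambda^{-3}-\lambda^{-2}+9\lambda^{-1}-17-61\lambda\\
&\qquad+39\lambda^2+35\lambda^3+40\lambda^4+30\lambda^5+20\lambda^6+10\lambda^7
\end{align*}
is positive on $[0.6,1]$. This function is convex, with $E(0.6)=7.470\ldots$ and $E'(0.6)=-18.136\ldots$. So $E\ge7.47-0.4\cdot18.14>0$.
\end{proof}

\begin{lem}\label{lem:four}
If $\ell=4$, then
\[
0.46<\lambda\le0.5,\quad a<0.262,\quad a\lambda^2>0.0549,\quad N<1,\quad0.84<y<0.86 .
\]
\end{lem}

\begin{proof}
We first show $\lambda\le1/2$, using $f=x^4+b_4$. Apply Lemma \ref{lem:top}(4) to the first entry of the critical value into $I^{n-2}$. It shows that $\sigma_{n-1}^4$ extends to a diffeomorphism on $I^{n-3}$ with non-negative Schwarzian derivative. By \eqref{eq:rec},
\[
\sigma_n^4=(\sigma_{n-1}^4)\circ\sigma_{n-3}\circ\sigma_{n-4},
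\]
and $\sigma_{n-3}\circ\sigma_{n-4}$ maps $[0,z_{n-5}]$ into $[0,z_{n-3}]\subset I^{n-3}$. So $\Phi_n=\phi_n^4$ extends, with $S\Phi_n\ge0$, to $[0,X_n]$, where $X_n=z_{n-5}/z_{n-1}\to\lambda^{-4}$. As $|\Phi_n'|^{-1/2}$ is positive and concave there,
\[
|\Phi_n'(x)|\ge|\Phi_n'(1)|\,\frac{(X_n-1)^2}{(X_n-x)^2}\qquad(0\le x\le1).
\]
Integrating over $[0,1]$ and letting $n\to\infty$ gives $1-\lambda^4\ge4\lambda^2(1-\lambda^4)$. Thus $\lambda\le1/2$.

Now \eqref{eq:a} gives $a\lambda^2\ge15^2/16^3>0.0549$. So $a>0.2$, and $N\le2-5a<1$. With $u=\lambda^2\le1/4$, the two sides of \eqref{eq:N} give
\[
\frac2a\ge\Bigl(\frac8{1-u^2}-3\Bigr)+\Bigl(3-5u+\frac{13u^2}{1+u}\Bigr)\ge8-5u+18u^2\ge8-\frac{25}{72}.
\]
Hence $a<0.262$. For $\lambda\le0.46$, \eqref{eq:a} would give $a>0.269$, so $\lambda>0.46$. Finally \eqref{eq:y} yields
\[
2<\frac1{1-0.46^4}+\frac1{4\cdot0.262}\le\frac1{1-y^4}\le\frac{16}{15}+\frac{256}{225}.
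\]
Therefore $0.84^4<1/2<y^4\le271/496<0.86^4$.
\end{proof}

\section{The drift}

For $\beta>0$ consider the operator
\[
\mathcal L_\beta\rho(x)=\beta\,|\phi'(x)|\,\rho(\phi(x))+\beta^{-1}\lambda\,\rho(\lambda x).
\]
It describes how the limiting walk acts on a density equal to $\beta^n\rho$ at level $n$. Let $\kappa(\beta)$ be its spectral radius on $C[0,1]$. This is a continuous function of $\beta$, since $\mathcal L_{\beta'}\le\max(\beta/\beta',\beta'/\beta)\mathcal L_\beta$. The whole section is devoted to the following statement.

\begin{prop}\label{prop:drift}
\begin{itemize}
\item[(1)] If $\ell\ge6$, then $\kappa(\beta)<1$ for some $\beta>1$.
\item[(2)] If $\ell=4$, then $\kappa(\beta)<1$ for some $\beta<1$, and $\kappa(5/8)>1$.
\end{itemize}
\end{prop}

\subsection{Invariant densities}
Let $\mathcal K$ be the set of positive functions $\rho$ on $\Delta$ for which $\rho^{-1/2}$ is concave. Such functions are convex.

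\begin{lem}\label{lem:cone}
The set $\mathcal K_1=\{\rho\in\mathcal K:\int_0^1\rho=1\}$ is compact for locally uniform convergence. For each $\beta>0$ there is $\rho_\beta\in\mathcal K_1$ with $\mathcal L_\beta\rho_\beta=\kappa(\beta)\rho_\beta$.
\end{lem}

\begin{proof}
The function $(r^{-2}+s^{-2})^{-1/2}$ is concave, and increasing in $r,s>0$. So $\mathcal K$ is a convex cone. On a compact subset of $\Delta$, the ratio of two values of a positive concave function on $\Delta$ is uniformly bounded. This gives compactness of $\mathcal K_1$.

If $r$ is affine and positive on $\Delta$, then $w=|\phi'|^{-1/2}\,r\circ\phi$ satisfies $w''=-\frac12(S\phi)w\le0$. Taking infima, $w$ is concave for every positive concave $r$. Hence $\mathcal L_\beta\mathcal K\subset\mathcal K$, and the Schauder--Tychonoff theorem gives an eigenfunction in $\mathcal K_1$. It is continuous and positive on $[0,1]$, so its eigenvalue is the spectral radius.
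\end{proof}

For $\rho\in\mathcal K$ put
\[
m_+=\int_0^{\lambda^2}\rho,\qquad m_-=\int_\lambda^y\rho .
\]
These are the masses of the points which make two steps up and two steps down. Let $\rho\in\mathcal K_1$ satisfy $\mathcal L_\beta\rho=\kappa\rho$, and put $p=\int_0^\lambda\rho$. Integrating over $[0,1]$ and over $[0,\lambda]$ gives
\begin{equation}\label{eq:int}
\kappa-1=(\beta-1)(1-p-p/\beta),\qquad \kappa p=\beta(1-p-m_-)+m_+/\beta .
\end{equation}
In particular,
\begin{align}
2p-1&=m_+-m_- &&\text{if }\beta=1,\label{eq:drift}\\
m_+&=\beta^2m_- &&\text{if }\beta\ne1\text{ and }\kappa=1.\label{eq:flux}
\end{align}
The number $2p-1$ in \eqref{eq:drift} is the drift. The next lemma is the central estimate.

\begin{lem}\label{lem:key}
Let $0<\beta\le1$, and let $\rho\in\mathcal K$ satisfy $\mathcal L_\beta\rho=\rho$ and $\rho(1)=1$. Put
\[
q=\lambda/\beta,\qquad R=(q+q^{-1})^{1/2},\qquad\eta=\frac{1-y}{y-\lambda}.
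\]
Then $q<1$, $\rho(\lambda)=R^{-2}$, $\rho(0)=\beta a/(1-q)$, and
\[
m_-\le\frac{1-\lambda}{\eta R^2+R},\qquad
m_+\ge\min\Bigl\{\frac{\lambda^2}{R^2},\ \frac{\beta a\lambda^2}{(1-q)\bigl(1+(1-q)N/2\bigr)}\Bigr\}.
\]
\end{lem}

\begin{proof}
The equation for $\rho$ is
\begin{equation}\label{eq:rho}
\rho(x)=\beta|\phi'(x)|\rho(\phi(x))+q\rho(\lambda x).
\end{equation}
Evaluating it at $0$ and at $1$, and using \eqref{eq:id}, gives the first three assertions.

We use the formula $\int_s^tl^{-2}=(t-s)/(l(s)l(t))$, valid for positive affine $l$. On $[\lambda,1]$ the concave function $\rho^{-1/2}$ lies above the affine function with $l(\lambda)=R$ and $l(1)=1$. This gives the bound for $m_-$.

Write $\rho'_\pm$ for the one-sided derivatives of the convex function $\rho$. If $\rho'_+(\lambda)<0$, then $\rho\ge R^{-2}$ on $[0,\lambda]$, so $m_+\ge\lambda^2/R^2$. Suppose then that $\rho'_+(\lambda)\ge0$. Differentiating \eqref{eq:rho} at $1$ from the left,
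\[
\rho'_-(1)=\frac{N_1\rho(\lambda)}q-\frac{\rho'_+(\lambda)}{q\lambda}+q\lambda\rho'_-(\lambda)\le\frac{N_1\rho(\lambda)}q=\frac{N_1}{1+q^2}.
\]
Differentiating at $0$ from the right, and using the last identity in \eqref{eq:id},
\[
(1-q\lambda)\rho'_+(0)=\beta a\bigl(N-a\rho'_-(1)\bigr)\ge-\beta aN\,\frac{1-q^2\lambda^2}{\lambda^2(1+q^2)} .
\]
Since $\lambda\le q$ and $N>0$, it follows that $\rho'_+(0)/\rho(0)\ge-(1-q)N/\lambda^2$. By concavity,
\[
\rho(x)^{-1/2}\le\rho(0)^{-1/2}\Bigl(1+\frac{(1-q)N}{2\lambda^2}\,x\Bigr)\qquad(x\ge0).
\]
Integration over $[0,\lambda^2]$ gives the second term of the minimum.
\end{proof}

\subsection{Order at least six}

\begin{lem}\label{lem:pos}
If $\ell\ge6$, then $m_+>m_-$ for every $\rho\in\mathcal K$ with $\mathcal L_1\rho=\rho$.
\end{lem}

\begin{proof}
Normalize $\rho(1)=1$ and apply Lemma \ref{lem:key} with $q=\lambda$. By Lemma \ref{lem:six} we have $\lambda>0.6$, $R<1.51$ and $\eta\ge7/13$. Thus
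\[
m_-\le\frac{1-\lambda}W,\qquad W=\tfrac7{13}R^2+R .
\]
The first term of the minimum exceeds this bound, because
\[
\frac{\lambda^2}{R^2}\,W=\lambda^2\Bigl(\frac7{13}+\frac1R\Bigr)>0.43>1-\lambda .
\]
By \eqref{eq:a} and Lemma \ref{lem:six}, the second term is at least $(1-\lambda)K^2/1.19$, where
\[
K=\tfrac16(\lambda^{-1}+1+\lambda+\lambda^2+\lambda^3+\lambda^4).
\]
It remains to show that $K^2W>1.19$ on $[0.6,1]$. Sums and positive powers of log-convex functions are log-convex, so $\log(K^2W)$ is a convex function of $\log\lambda$. At $\lambda=0.6$,
\[
K=0.6620\ldots,\quad W=2.7260\ldots,\quad \frac{2K'}K=0.687\ldots,\quad\frac{W'}W=-0.567\ldots .
\]
Hence $K^2W$ increases on $[0.6,1]$, and $K^2W\ge0.662^2\cdot2.726>1.19$.
\end{proof}

\subsection{Order four}

\begin{lem}\label{lem:neg}
If $\ell=4$, then $m_+<m_-$ for every $\rho\in\mathcal K$ with $\mathcal L_1\rho=\rho$.
\end{lem}

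\begin{proof}
By Lemmas \ref{lem:key} and \ref{lem:four},
\[
\frac{\rho(0)}{\rho(\lambda)}=a\,\frac{1+\lambda^2}{\lambda(1-\lambda)}\le5a<1.15^2 .
\]
Let $l(x)=\lambda+0.15x$, and scale $\rho$ so that $\rho(\lambda)^{-1/2}=l(\lambda)$. Then $\rho(0)^{-1/2}\ge l(0)$. By concavity, $\rho^{-1/2}\ge l$ on $[0,\lambda]$ and $\rho^{-1/2}\le l$ on $[\lambda,1]$. Since $0.46<\lambda\le0.5$ and $y>0.84$,
\[
m_+\le\frac1{1+0.15\lambda}<0.936,\qquad m_-\ge\frac{0.84-\lambda}{1.15\lambda(\lambda+0.126)}>0.944 .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:slow}
If $\ell=4$, then $\kappa(\beta)\ne1$ for $0<\beta\le5/8$.
\end{lem}

\begin{proof}
Suppose $\kappa(\beta)=1$, and apply Lemma \ref{lem:key} to a multiple of $\rho_\beta$. By Lemma \ref{lem:four} we have $0.736\le q<1$, so $\sqrt2\le R<1.45$. Also $\eta\ge0.14/0.4=0.35$. Thus $\eta+1/R>1$, and
\[
m_-<0.54/R^2\le0.27 .
\]
On the other hand,
\[
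\frac{m_+}{\beta^2}\ge\min\Bigl\{\frac{0.736^2}{R^2},\ \frac{0.0549}{0.625\cdot0.264\cdot1.132}\Bigr\}\ge\min\Bigl\{\frac{0.54}{R^2},\ 0.29\Bigr\}>m_- .
\]
This contradicts \eqref{eq:flux}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:drift}]
Let $\beta\to1$, from above if $\ell\ge6$ and from below if $\ell=4$. By \eqref{eq:int}, $\kappa(\beta)\to1$. By compactness, a subsequence of the $\rho_\beta$ converges to some $\rho\in\mathcal K_1$ with $\mathcal L_1\rho=\rho$. Along it, the factor $1-p-p/\beta$ in \eqref{eq:int} tends to $m_--m_+$, by \eqref{eq:drift}. By Lemmas \ref{lem:pos} and \ref{lem:neg}, this limit has the sign opposite to that of $\beta-1$. So $\kappa(\beta)<1$ eventually.

Evaluating $\mathcal L_\beta\rho_\beta$ at $0$ gives $\kappa(\beta)>\lambda/\beta$, so $\kappa(\lambda)>1$. For $\ell=4$, continuity and Lemma \ref{lem:slow} now give $\kappa(5/8)>1$.
\end{proof}

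\section{Cantor attractors}

Let $f\in\mathscr F_\ell$, and let $B=\{x\in I:\omega(x)\subset\Omega\}$. By minimality, $\omega(x)=\Omega$ for $x\in B$.

\begin{lem}\label{lem:01}
Let $X\subset I$ be measurable with $f(X)\subset X$. If $|X\setminus B|>0$, then $X$ has full measure in $I$.
\end{lem}

\begin{proof}
Let $x\notin B$ be a density point of $X$. Its orbit visits some open interval $U\Subset I\setminus\Omega$ infinitely often. All critical values of the iterates of $f$ lie in $\Omega$. So the pullbacks of $U$ to $x$ are diffeomorphic, with bounded distortion by the Koebe principle. They shrink to $x$ by mixing. Hence $X$ has full measure in $U$, and by mixing also in $I$.
\end{proof}

For a large integer $m$, we stop the walk of Section \ref{sec:ind} when it reaches level $m$. On densities $u=(u_n)_{n>m}$, where each $u_n$ is a function on $[0,1]$, the stopped walk acts by
\[
(\mathcal Pu)_n(x)=\lambda_{n-1}u_{n-1}(\lambda_{n-1}x)+|\phi_{n+1}'(x)|\,u_{n+1}(\phi_{n+1}(x)),\qquad u_m:=0 .
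\]
Let $\mathbf 1_n$ be the density equal to $1$ at level $n$ and to $0$ elsewhere. Put $u^\beta_n=\beta^n\rho_\beta$. Since $\lambda_n\to\lambda$ and $\phi_n\to\phi$ in $C^1[0,1]$, for each $\epsilon>0$ and all large $m$ we have
\begin{equation}\label{eq:super}
\mathcal Pu^\beta\le(\kappa(\beta)+\epsilon)u^\beta,\qquad(\mathcal Pu^\beta)_n\ge(\kappa(\beta)-\epsilon)u^\beta_n\quad(n>m+1).
\end{equation}
Choose $\beta$ with $\kappa(\beta)<1$ as in Proposition \ref{prop:drift}, and fix $\theta\in(\kappa(\beta),1)$. As $\mathbf 1_n\le C\beta^{-n}u^\beta$, for all large $m$ we get
\begin{equation}\label{eq:decay}
\mathcal P^j\mathbf 1_n\le C\theta^j\beta^{-n}u^\beta\qquad(j\ge0,\ n>m).
\end{equation}

\subsection{Existence of wild attractors}

\begin{proof}[Proof of Theorem \ref{thm:2}(1)]
Here $\beta>1$. Start the walk at level $n$ with Lebesgue measure. By \eqref{eq:decay}, the expected number of visits to a level $i>m$ is at most $C\beta^{i-n}/(1-\theta)$. So almost every walk visits each level finitely often. Taking $i=m+1$ and $n$ large, we see that a set of positive measure is never stopped. For almost every point of this set the level tends to infinity.

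Unless such a point is a preimage of $c$, its walk makes infinitely many steps down. During a step down from level $i$, its $f$-orbit stays in the floors of level $i$. By Lemma \ref{lem:top}(1), the orbit converges to $\Omega$. Hence $|B|>0$, and Lemma \ref{lem:01} applied to $X=I\setminus B$ gives $|I\setminus B|=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
For $d\ge4$ we have $2^{d-1}\ge8$. Apply Theorem \ref{thm:2}(1) to the polynomial of Proposition \ref{prop:real}.
\end{proof}

\subsection{Typical orbits in order four}

\begin{proof}[Proof of Theorem \ref{thm:2}(2)]
Now $\beta<1$, so $u^\beta$ is integrable. By \eqref{eq:decay}, for all large $m$ almost every walk is stopped.

\smallskip\noindent\emph{Step 1: almost every orbit is dense.}
Let $Y$ be the set of points whose $g$-orbit is defined forever and accumulates on $c$. It is forward invariant under $g$, and $Y\cap I^1$ is symmetric. By Lemma \ref{lem:top}(3), every point of $B$ has an iterate in $Y$.

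Suppose $|Y|>0$, and take a density point of $Y$. By Lemma \ref{lem:top}(4) and the Koebe principle, it has neighborhoods which are mapped onto $I^n$ with uniformly bounded distortion. They shrink to a point, as in Lemma \ref{lem:top}(1). So the density of $Y$ in $I^n$, and hence in $[0,z_n]$, tends to $1$.

Fix a large $m$. By mixing, some interval $D\subset(0,z_m)$ has an $f$-image in $I^0\setminus(I^1\cup J^1)$, so $D\cap Y=\emptyset$. For $n>m$, the stopped walk partitions almost all of $[0,z_n]$ into intervals, each mapped onto $\pm[0,z_m]$ by an iterate of $g$. By \eqref{eq:delta} the inverse branches extend to $\pm\Delta_m$. So their distortion is bounded independently of $n$; the fixed coordinate change $\chi$ does not affect this. Thus the preimages of $\pm D$ fill a definite proportion of $[0,z_n]$, a contradiction.

We conclude that $|Y|=|B|=0$. By Lemma \ref{lem:01}, the points whose orbit avoids a given open subinterval of $I$ form a null set. Hence almost every orbit is dense.

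\smallskip\noindent\emph{Step 2: the stopped walk takes infinite expected time.}
Let $u=u^{5/8}$. Since $\kappa(5/8)>1$, \eqref{eq:super} gives $u\le\mathcal Pu+C\mathbf 1_{m+1}$ for all large $m$. Iterating,
\[
u\le\mathcal P^iu+C\sum_{j<i}\mathcal P^j\mathbf 1_{m+1}.
\]
As $u$ is integrable and almost every walk is stopped, $\mathcal P^iu\to0$ in $L^1$. So $\sum_j\mathcal P^j\mathbf 1_{m+1}\ge u/C$. For the walk started at level $m+1$, the expected number of steps down from level $n$ is therefore at least a constant times $(5/8)^n$. Each of them uses $s_n$ iterates of $f$. Since $s_{n+1}/s_n\to(1+\sqrt5)/2>8/5$, the expected number of iterates of $f$ before stopping is infinite.

\smallskip\noindent\emph{Step 3: equidistribution.}
Let $U\Subset I\setminus\Omega$ be a nice interval, and let $e(x)\ge1$ be the first entry time of $x$ into $U$. By Step 1, the first return map to $U$ is defined almost everywhere. All branches of its iterates are onto $U$ and have uniformly bounded distortion. So it has an ergodic invariant probability measure with density bounded above and below \cite[Chapter V]{MS}.

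Choose $m$ so large that the floors of all levels above $m$ miss $U$. By Step 2, $\int_{I^m}e=\infty$. Choose $j$ with $f^j(U)\supset I^m$. As $f^j$ is Lipschitz, $\int_Ue\circ f^j=\infty$. On $U$, the function $e\circ f^j$ is at most the sum of the first $j+1$ return times. Hence the return time is not integrable. By the ergodic theorem, almost every orbit visits $U$ with frequency zero.

The preimages of a periodic orbit in $\operatorname{int}I$ are dense. So every compact subset of $I\setminus\Omega$ is covered by the closures of finitely many such intervals $U$. For almost every $x$, all weak limits of $\frac1n\sum_{j<n}\delta_{f^j(x)}$ are thus supported on $\Omega$, and they equal $\mu_\Omega$ by unique ergodicity. An absolutely continuous invariant probability measure would then equal $\mu_\Omega$. This is impossible, since $|\Omega|\le|B|=0$.
\end{proof}

Corollary \ref{cor:cubic} follows from Theorem \ref{thm:2}(2) and Proposition \ref{prop:real} with $d=3$.

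\begin{thebibliography}{BKNS}

\bibitem[BKNS]{BKNS} H. Bruin, G. Keller, T. Nowicki and S. van Strien, \emph{Wild Cantor attractors exist}, Ann. of Math. 143 (1996), 97--130.

\bibitem[BT]{BT} H. Bruin and M. Todd, \emph{Wild attractors and thermodynamic formalism}, Monatsh. Math. 178 (2015), 39--83.

\bibitem[Bu]{Bu} X. Buff, \emph{Fibonacci fixed point of renormalization}, Ergodic Theory Dynam. Systems 20 (2000), 1287--1317.

\bibitem[DG]{DG} A. Dudko and D. Gaidashev, \emph{Wild attractors for Fibonacci maps}, arXiv:2406.19019.

\bibitem[E]{E} H. Epstein, \emph{New proofs of the existence of the Feigenbaum functions}, Comm. Math. Phys. 106 (1986), 395--426.

\bibitem[GSS]{GSS} J. Graczyk, D. Sands and G. \'Swi\c atek, \emph{Metric attractors for smooth unimodal maps}, Ann. of Math. 159 (2004), 725--740.

\bibitem[J]{J} H. Ji, \emph{Wild attractor exists for symmetric Fibonacci bimodal map}, arXiv:2609.14905.

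\bibitem[JM]{JM} H. Ji and W. Ma, \emph{Decay of geometry for a class of cubic polynomials}, arXiv:2304.10689.

\bibitem[KN]{KN} G. Keller and T. Nowicki, \emph{Fibonacci maps re(a$\ell$)visited}, Ergodic Theory Dynam. Systems 15 (1995), 99--120.

\bibitem[LS]{LS} G. Levin and G. \'Swi\c atek, \emph{Limit drift}, arXiv:1403.4418.

\bibitem[L]{L} M. Lyubich, \emph{Combinatorics, geometry and attractors of quasi-quadratic maps}, Ann. of Math. 140 (1994), 347--404.

\bibitem[LM]{LM} M. Lyubich and J. Milnor, \emph{The Fibonacci unimodal map}, J. Amer. Math. Soc. 6 (1993), 425--457.

\bibitem[Ma]{Ma} M. Martens, \emph{Distortion results and invariant Cantor sets of unimodal maps}, Ergodic Theory Dynam. Systems 14 (1994), 331--349.

\bibitem[MS]{MS} W. de Melo and S. van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem[Mi]{Mi} J. Milnor, \emph{On the concept of attractor}, Comm. Math. Phys. 99 (1985), 177--195.

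\bibitem[Mis]{Mis} M. Misiurewicz, \emph{Absolutely continuous measures for certain maps of an interval}, Publ. Math. IH\'ES 53 (1981), 17--51.

\bibitem[MoS]{MoS} C. G. Moreira and D. Smania, \emph{Metric stability for random walks (with applications in renormalization theory)}, arXiv:math/0503736.

\bibitem[Sh]{Sh} W. Shen, \emph{Decay of geometry for unimodal maps: an elementary proof}, Ann. of Math. 163 (2006), 383--404.

\bibitem[Sm]{Sm} D. Smania, \emph{Puzzle geometry and rigidity: the Fibonacci cycle is hyperbolic}, J. Amer. Math. Soc. 20 (2007), 629--673; theorem numbering as in arXiv:math/0203164.

\bibitem[SV]{SV} G. \'Swi\c atek and E. Vargas, \emph{Decay of geometry in the cubic family}, Ergodic Theory Dynam. Systems 18 (1998), 1311--1329.

\bibitem[Z]{Z} R. Zhang, \emph{Zero area of quartic Fibonacci Julia sets}, arXiv:2611.18993.

\end{thebibliography}

\end{document}
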